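\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\title{The critical dimension of biased Tic-Tac-Toe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\danger}{\mathsf{dang}}

\begin{document}
\maketitle

\begin{abstract}
We determine asymptotically, for every bias $b$, the least dimension $d$
for which Maker wins the $(1:b)$ Maker-Breaker version of Tic-Tac-Toe on
the cube $[n]^d$. It equals $(\frac12+o(1))\ln(b+1)\,n^2/\ln n$, and we
locate it within a factor $1+O(n^{-1/10})$. For $b=1$ this answers the
question of Beck whether the order of magnitude is $n^2/\ln n$ or $n^2$.
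The main tool is a winning criterion for Breaker in games on collinear
sets, in which only a few points of each winning set need to have small
degree. It is proved by a random strategy supported by a simulated box
game. We obtain the analogous result for combinatorial lines as well.
\end{abstract}

\section{Introduction}

A $(1:b)$ \emph{Maker-Breaker game} is specified by a finite \emph{board}
$V$, a family $\mc F\subseteq 2^V$ of \emph{winning sets}, and a positive
integer $b$, the \emph{bias}. In each round Maker picks one unclaimed
element of $V$, after which Breaker picks $b$ of them. Maker wins if he
eventually owns a whole winning set, and Breaker wins if he prevents
this. Exactly one of them has a winning strategy. Additional elements
never harm their owner, so we may allow Breaker to take fewer than $b$.

One of the oldest examples is multidimensional \emph{Tic-Tac-Toe}, studied
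by Hales and Jewett \cite{HJ}. Its board is $[n]^d$. A \emph{template} is
a word of length $d$ over $[n]\cup\{+,-\}$ containing at least one sign.
For $a\in[n]$, its point in \emph{position} $a$ is obtained by writing $a$
for each $+$ and $n+1-a$ for each $-$. These $n$ points form a
\emph{geometric line}, and the geometric lines are the winning sets. Lines
of templates in which $-$ does not occur are called \emph{combinatorial}.
Since $[n]^{d+1}$ contains a copy of $[n]^d$, there is a \emph{critical
dimension} $d^*(n,b)$ such that Maker wins the $(1:b)$ game exactly when
$d\ge d^*(n,b)$.

The pairing strategies of Hales and Jewett show that
$d^*(n,1)=\Omega(\ln n)$. The potential method of Erd\H{o}s and Selfridge
\cite{ES} improves this to $\Omega(n/\ln n)$. To our knowledge, the best
bounds so far are those of Beck.

\begin{theorem}[Sections 12 and 34 in \cite{Beck}]\label{thm:Beck}
As $n$ tends to infinity,
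\[
  \left(\frac{\ln 2}{16}+o(1)\right)\frac{n^2}{\ln n}\le d^*(n,1)\le
  \left(\frac{\ln 2}{2}+o(1)\right)n^2 .
\]
\end{theorem}

Beck \cite{Beck} asked which of the two orders of magnitude is the right
one. His upper bound compares the number of lines with the number of
points in the whole cube. For the lower bound he first shortens every
line, keeping only points of small degree, and then splits the play into
a ``big game'', governed by a potential, and a ``small game'', in which
the endangered lines are blocked. Each of these two steps loses a
constant factor. The first loss comes from the irregularity of the cube:
near the critical dimension, most points of a line may have very large
degree. If such points are kept, then Maker can save them for last, and
there are too many lines through them for a union bound.

We overcome this with an idea of Ferber, Krivelevich and Naves
\cite{FKN}, who built on the random strategy of Bednarska and \L uczak
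\cite{BL}. In \cite{FKN} a player follows a random strategy and, at the
same time, simulates a box game with one box for each vertex. By always
serving the box of highest \emph{danger}, he prevents his opponent from
concentrating on any vertex, at the price of a logarithm in the number of
boxes. It then suffices that his goal survives a small loss at each
vertex. Here we give this scheme to Breaker. No random graph is generated.
The boxes are the points of the board, and the danger of a point is the
total weight of the lines through it that Maker has brought into play.
Breaker spends a tiny random fraction of his turns on the box game, and
this makes points of large degree as good as points of small degree. The
small local loss is a bounded allowance of points which Breaker concedes
on each line.

This approach applies to the following families.

\begin{definition}
A family $\mc F$ of subsets of a finite set $V\subseteq\mathbb R^d$ is
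\emph{straight} if each member lies on a Euclidean line, and no such line
contains two members.
\end{definition}

In particular, two members of a straight family share at most one point.
We prove the following criterion.

\begin{theorem}\label{thm:main}
There is an absolute constant $k_0$ such that the following holds for all
integers $k\ge k_0$ and $b\ge1$. Put $s=\lceil k^{0.9}\rceil$, and assume
that
\begin{enumerate}[$(i)$]
\item $\mc F$ is a straight family of $k$-subsets of $V$,
\item $|V|\le (b+1)^{k^{2.1}}$,
\item every point lies in at most $(b+1)^{k^{1.2}}$ members of $\mc F$, and
\item every $F\in\mc F$ has a subset $K(F)$ of at least $3s$ points, in
such a way that every point lies in $K(F)$ for at most $(b+1)^{k-10s}$
members $F$.
\end{enumerate}
Then Breaker wins the $(1:b)$ game $\mc F$.
\end{theorem}

Maker wins on a regular straight family once its degree exceeds
$k(b+1)^k$ (see Lemma~\ref{lem:maker}). Thus Theorem~\ref{thm:main} needs
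a degree bound close to this value on only $o(k)$ points of each winning
set. For other recent progress on degree conditions for Breaker, by a
different method, see Chen, Chen and Yang \cite{CCY}.

The first application settles Beck's problem. It also gives the leading
constant, and it is uniform in the bias.

\begin{theorem}\label{thm:geom}
Let $n$ be larger than an absolute constant, let $b\ge1$, and define
$\rho$ by $\rho\ln\rho=n/2$. In the $(1:b)$ game on the geometric lines of
$[n]^d$,
\begin{enumerate}[$(i)$]
\item Breaker wins if $d\le(1-20n^{-1/10})\,n\rho\ln(b+1)$, and
\item Maker wins if $d\ge(1+n^{-1/10})\,n\rho\ln(b+1)$.
\end{enumerate}
In particular,
\[
  d^*(n,b)=\left(\frac{\ln(b+1)}{2}+o(1)\right)\frac{n^2}{\ln n}.
\]
\end{theorem}

The proof of $(ii)$ is short. Maker restricts himself to a part of the
cube which is much denser than the cube itself. Most of the work goes
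into showing that he can do no better.

Now consider ordinary Tic-Tac-Toe, where the two players take one point
per turn and the first to complete a line wins. Each player can use
Breaker's strategy, so the range of known draws grows by a factor of $8$.

\begin{corollary}
For every fixed $\varepsilon>0$ and large $n$, ordinary Tic-Tac-Toe on
$[n]^d$ is a draw whenever $d\le(\frac{\ln2}{2}-\varepsilon)\,n^2/\ln n$.
\end{corollary}

The second application concerns combinatorial lines, for which the
critical dimension turns out to be asymptotically twice as large.

\begin{theorem}\label{thm:comb}
Statements $(i)$ and $(ii)$ of Theorem~\ref{thm:geom} hold for the game on
the combinatorial lines of $[n]^d$, with $\rho$ defined by
$\rho\ln\rho=n$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:geom} also gives the largest bias $b^*$ at which Maker
wins on a given cube. If $d=\omega(n^2/\ln n)$, then
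$\ln b^*=(2+o(1))\,d\ln n/n^2$. On the other hand, Maker need not complete
his line before his opponent does, so part $(ii)$ says nothing about the
winner of ordinary Tic-Tac-Toe.
\end{remark}

Section~\ref{sec:aux} collects three tools. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:main}, and Theorems~\ref{thm:geom}
and~\ref{thm:comb} are derived in Section~\ref{sec:app}. Two standard
arguments are deferred to the appendix.

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$, and $\beta=\ln(b+1)$ throughout. The
\emph{degree} of a point is the number of winning sets containing it. The
parameters $k$ and $n$ are always assumed to exceed a suitable absolute
constant. Constants hidden in $O(\cdot)$ are absolute; in particular they
depend neither on $b$ nor on $d$. We have not tried to improve the
exponent $1/10$.

\section{Auxiliary results}\label{sec:aux}

\subsection{Points and lines}

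We use the Szemer\'edi--Trotter theorem. It is usually stated in the
plane, and it extends to $\mathbb R^d$ by a generic projection.

\begin{theorem}[\cite{ST}]\label{thm:ST}
For every set of $P$ points in $\mathbb R^d$ and every $s\ge2$, the number
of lines containing at least $s$ of the points is $O(P^2/s^3+P/s)$.
\end{theorem}

\begin{lemma}\label{lem:loose}
Let $s=\lceil k^{0.9}\rceil$ and $m=\lceil k^{1.21}\rceil$. Every straight
family of at least $s^2/8$ sets of size $k$ has members $F_1,\dots,F_m$
such that each $F_j$ has fewer than $s$ points in
$F_1\cup\dots\cup F_{j-1}$.
\end{lemma}

\begin{proof}
Take a longest sequence with this property, and suppose that its length is
less than $m$. Its union has at most $mk$ points and contains at least $s$
points of every member of the family. By Theorem~\ref{thm:ST} the family
has $O(k^{1.72})$ members, which is less than $s^2/8$.
\end{proof}

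\subsection{The box game}

The next lemma is a weighted form of the danger bound for the box game of
Chv\'atal and Erd\H{o}s \cite{CE}. It plays the role that the MinBox
theorem plays in \cite{FKN}. There are $N$ boxes, each of \emph{danger}
zero at the start. In each round the first player raises the dangers of
the remaining boxes by at most $q$ in total, and he may remove any boxes
he likes. The second player then removes one remaining box, if there is
one.

\begin{lemma}\label{lem:box}
If the second player always removes a box of highest danger, then no
danger ever exceeds $q(1+\ln N)$.
\end{lemma}

The appendix gives the proof, which follows the average danger argument of
\cite{GS,FKN}.

\subsection{A criterion for Maker}

For Maker's side we need a convenient form of Beck's weak win criterion
\cite{Beck82,Beck}. Its proof is also in the appendix.

\begin{lemma}\label{lem:maker}
Let $\mc F$ be a family of $n$-subsets of $V$, any two of which share at
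most one element. If $|\mc F|>(b+1)^n|V|$, then Maker wins the $(1:b)$
game $\mc F$.
\end{lemma}

\section{Proof of the main result}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a deterministic strategy of Maker. We describe a random strategy for
Breaker which beats it with probability at least $1/2$. Hence Maker has no
winning strategy, and so Breaker has one. The division of the play into a
potential game and a small blocking game goes back to Beck \cite{Beck}.
Potentials for a hypergraph which grows during the play appear in
\cite{ABKNP}.

We may assume that $\mc F\ne\emptyset$. Set
\[
  \delta=\frac1{bk},\qquad \lambda=1+(1-\delta)b,\qquad
  g_1=k-6s,\qquad g_2=k-3s,\qquad z_i=\lambda^{2s-g_i}.
\]
Since $\lambda=b+1-1/k$, we have $\lambda\ge\max\{b,3/2\}$ and
$\lambda^2\ge b+1$. Also $\lambda\ge(1-1/k)(b+1)$, which gives
\begin{equation}\label{eq:key}
  (b+1)^{k-10s}\le \tfrac14(b+1)^{k-9s}\le\lambda^{k-9s}.
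\end{equation}

From time to time Breaker will \emph{freeze} a pair of unclaimed points,
which are then \emph{partners} and count as frozen for the rest of the
game. A point is \emph{available} if it is neither claimed nor frozen.

Every winning set is \emph{pending} at the start. A pending set stops
being pending in one of two ways. It becomes \emph{blocked} when Breaker
claims an available point in it, and it becomes \emph{secured} when
Breaker freezes a pair for it. Both states are final. Let $M(F)$ be the
set of points of $F$ which Maker claimed while they were available and $F$
was pending. Thus each point of a pending set $F$ is available, is frozen,
or belongs to $M(F)$. We call $F$ \emph{asleep} if
$M(F)\cap K(F)=\emptyset$, and \emph{awake} otherwise. A pending set with
exactly $s$ frozen points is \emph{saturated}.

The \emph{weight} of a subfamily $\mc T\subseteq\mc F$ is $w(\mc T)=0$ if
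$\mc T$ has a blocked member, and otherwise
\[
  w(\mc T)=\lambda^{\left|\bigcup_{F\in\mc T}M(F)\right|}.
\]
We abbreviate $w(\{F\})$ to $w(F)$. Note that
\begin{equation}\label{eq:sub}
  w(\mc T\cup\{F\})\le w(\mc T)\,w(F).
\end{equation}

Let $\mc Y$ be the collection of all unions of at most $s$ winning sets
which all meet one common winning set. Then $\mc F\subseteq\mc Y$, and
$|Y|\le k^2$ for every $Y\in\mc Y$. By $(ii)$ and $(iii)$,
\begin{equation}\label{eq:Y}
  \ln|\mc Y|=O(k^{2.1}\beta)+s\cdot O(k^{1.2}\beta)=O(k^{2.1}\beta).
\end{equation}
For each $Y\in\mc Y$, Breaker keeps two lists of winning sets and a number
for each list. The list $\mc L_1(Y)$ never changes. It consists of all $F$
with $K(F)\cap Y\ne\emptyset$, and $S_1(Y)=|\mc L_1(Y)|$. The list
$\mc L_2(Y)$ is empty at the start, and $S_2(Y)=0$. Every point $y$ also
has a danger $\danger(y)$, which is zero at the start. Define the
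potential
\[
  \Phi=\sum_{i=1}^2\sum_{Y\in\mc Y}e^{-z_iS_i(Y)}
  \sum_{\mc T\subseteq\mc L_i(Y)}z_i^{|\mc T|}\,w(\mc T).
\]
For an available point $y$, let $\Phi(y)$ be the sum of those terms of
$\Phi$ in which $\mc T$ has a pending member containing $y$.

\medskip\noindent\textbf{Breaker's strategy $S_B$:} Let $x$ be the point
that Maker has just claimed. If $x$ is frozen, then Breaker claims its
partner and does nothing else. If $x$ was available, then Breaker goes
through two stages.

\textbf{Stage 1:} Breaker updates his records.
\begin{enumerate}[$(a)$]
\item He adds $x$ to $M(F)$ for every pending $F$ containing $x$.
\item For each set $F$ that has just woken up, he adds $w(F)$ to
$\danger(y)$ for every available $y\in F$. Moreover, for every $Y\in\mc Y$
containing an available point of $F$, he puts $F$ on the list $\mc L_2(Y)$
and adds $w(F)$ to $S_2(Y)$.
\item He secures, one at a time, all pending sets $F$ which are asleep
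with $|M(F)|=g_1$ or awake with $|M(F)|=g_2$. To secure $F$ he freezes two
available points of $F$ that lie in no saturated set other than $F$. If
$F$ is asleep, both points must be taken from $K(F)$. If there are no two
such points, Breaker resigns.
\end{enumerate}

\textbf{Stage 2:} Breaker tosses a coin which shows heads with probability
$\delta$. On heads he claims one available point of highest danger. On
tails he claims $b$ available points one after another, each time choosing
$y$ with the current value of $\Phi(y)$ as large as possible. If the
available points run out, he ends his turn.

\medskip
Two winning sets share at most one point, so securing $F$ gives every
other set at most one new frozen point. It follows that a pending set
never has more than $s$ frozen points.

If Breaker never resigns, then he wins. Indeed, a blocked set contains one
of his points. A secured set contains a frozen pair, and Maker never gets
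both points of a pair. Finally, a set $F$ that is still pending at the end
would have at least $k-g_2-s>0$ available points, which is impossible once
the board is full. We show in four claims that Breaker is unlikely to
resign.

Let $\Phi_0$ be the initial potential. Let $\Phi_t$ be the potential after
step $(b)$ following Maker's $t$-th claim of an available point. If there
is no such claim, let $\Phi_t$ be the potential when play stops. Put
\[
  \Lambda=8\lambda|\mc Y|,\qquad
  \tau=\left\lceil\delta^{-1}\ln(4|V|)\right\rceil .
\]
By \eqref{eq:Y}, $\ln\Lambda=O(k^{2.1}\beta)$.

\begin{claim}\label{claim1}
With probability at least $1/2$, we have $\Phi_t\le\Lambda$ for all
$t\ge0$, and the coin never shows $\tau$ tails in a row.
\end{claim}

\begin{proof}
We first record how $\Phi$ changes. Step $(a)$ multiplies by $\lambda$
exactly the terms counted in $\Phi(x)$, so it raises $\Phi$ by
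$(\lambda-1)\Phi(x)$. Step $(b)$ does not raise $\Phi$. To see this, note
that by \eqref{eq:sub}, putting $F$ on $\mc L_2(Y)$ multiplies the inner
sum by at most $1+z_2w(F)$, while the factor in front of it is multiplied
by $e^{-z_2w(F)}$. Step $(c)$ and moves on frozen points leave $\Phi$
unchanged. When Breaker claims an available point $y$, the potential drops
by $\Phi(y)$, and no value $\Phi(y')$ increases.

At the start all weights equal $1$. Since $e^{-zS}(1+z)^S\le1$, we get
$\Phi_0\le2|\mc Y|$, and hence $\Phi_1\le2\lambda|\mc Y|$.

Let $t\ge1$ and condition on the play up to the $t$-th toss. Let $\mu$ be
the maximum of $\Phi(y)$ over the available points just before this toss
(a maximum over no points is $0$). On heads,
\[
  \Phi_{t+1}-\Phi_t\le(\lambda-1)\mu=(1-\delta)b\mu .
\]
On tails, let $\mu'\le\mu$ be the corresponding maximum after Breaker's
turn. His first point lowers $\Phi$ by $\mu$, and the others lower it by
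at least $(b-1)\mu'$ in total. Using $\lambda\ge b$ we obtain
\[
  \Phi_{t+1}-\Phi_t\le-\mu-(b-1)\mu'+(\lambda-1)\mu'
  \le-(b+1-\lambda)\mu=-\delta b\mu .
\]
So the expected change is at most
$\delta(1-\delta)b\mu-(1-\delta)\delta b\mu=0$, and $(\Phi_t)_{t\ge1}$ is
a nonnegative supermartingale. By the maximal inequality it exceeds
$4\Phi_1$ with probability at most $1/4$.

There are at most $|V|$ tosses, so the probability of $\tau$ consecutive
tails is at most $|V|(1-\delta)^\tau\le1/4$.
\end{proof}

From now on assume that the event of Claim~\ref{claim1} holds. Then
$\Phi\le\Lambda$ whenever Maker is about to move, and also throughout step
$(c)$. The next claim limits what Maker can wake up with one move.

\begin{claim}\label{claim2}
We have $z_1S_1(Y)\le1$ for every $Y\in\mc Y$. Moreover, the sets treated
in any one execution of step $(b)$ have total weight at most
$\lambda^{g_1+1}\log_2(e\Lambda)$.
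\end{claim}

\begin{proof}
By $(iv)$ and \eqref{eq:key},
$z_1S_1(Y)\le\lambda^{8s-k}\cdot k^2\lambda^{k-9s}\le1$.

Consider the position just before Maker claims the available point $x$.
The sets that are about to wake up form the family $\mc A$ of pending,
asleep sets $F$ with $x\in K(F)$. Suppose that $\mc A\neq\emptyset$, and
choose $Y\in\mc Y$ containing $x$. Then $\mc A\subseteq\mc L_1(Y)$. The
members of $\mc A$ meet only in $x$, so their sets $M(F)$ are pairwise
disjoint. Therefore
\[
  \prod_{F\in\mc A}\bigl(1+z_1w(F)\bigr)
  =\sum_{\mc T\subseteq\mc A}z_1^{|\mc T|}w(\mc T)
  \le e^{z_1S_1(Y)}\Phi\le e\Lambda .
\]
Each $F\in\mc A$ has $w(F)<\lambda^{g_1}$, since otherwise it would have
been secured. Also $z_1\ge\lambda^{-g_1}$, and $1+u\ge2^u$ for
$0\le u\le1$. It follows that
$\sum_{F\in\mc A}w(F)\le\lambda^{g_1}\log_2(e\Lambda)$. Step $(a)$
multiplies each of these weights by $\lambda$.
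\end{proof}

We now use the box game to show that the second lists are also light,
although their members may pass through points of very large degree.

\begin{claim}\label{claim3}
At all times, $z_2S_2(Y)\le1$ for every $Y\in\mc Y$.
\end{claim}

\begin{proof}
Regard the points as boxes, and remove a box when its point stops being
available. Only the dangers of remaining boxes are ever raised. End a
round of the box game each time the coin shows heads, so that each round
ends with the removal of a box of highest danger. A round contains at most
$\tau$ executions of step $(b)$. By Claim~\ref{claim2}, the total danger
added in a round is at most
$q=\tau k\lambda^{g_1+1}\log_2(e\Lambda)$. Lemma~\ref{lem:box} now gives
$\danger(y)\le q(1+\ln|V|)$ for every point $y$.

Whenever $S_2(Y)$ grows, the danger of some point of $Y$ grows by the same
amount. We have $\ln|V|=O(k^{2.1}\beta)$, $\tau=O(bk^{3.1}\beta)$ and
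$\beta\le b\le\lambda$. Consequently
\[
  S_2(Y)\le\sum_{y\in Y}\danger(y)
  =O(k^{11}b\beta^3)\,\lambda^{g_1+1}
  =O(k^{11})\,\lambda^{g_1+5}\le\lambda^{g_1+s}=1/z_2 . \qedhere
\]
\end{proof}

\begin{claim}\label{claim4}
Breaker never resigns.
\end{claim}

\begin{proof}
Suppose that Breaker resigns while trying to secure $F$. If $F$ is asleep,
then $K(F)$ contains no point of $M(F)$ and at most $s$ frozen points, so
it contains at least $2s$ available points. If $F$ is awake, then $F$
contains at least $k-g_2-s=2s$ available points. In either case, all but
at most one of these points lie in saturated sets other than $F$. Each
such set meets $F$ only once, so we can choose $s$ distinct saturated sets
meeting $F$. Let $Y\in\mc Y$ be their union.

Each of the $s$ sets has $s$ frozen points, and any two of them share at
most one point. Hence $Y$ has at least $s^2-\binom s2\ge s^2/2$ frozen
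points. These were frozen for at least $s^2/4$ different secured sets.

Let $F'$ be one of these secured sets, and let $y\in Y$ be a point frozen
for it. If $F'$ is asleep, then $|M(F')|=g_1$ and $y\in K(F')$, so
$F'\in\mc L_1(Y)$. If $F'$ is awake, then $|M(F')|=g_2$. In this case $y$
was available when $F'$ woke up, so $F'\in\mc L_2(Y)$. Thus, for some
$i\in\{1,2\}$, the list $\mc L_i(Y)$ contains at least $s^2/8$ secured
sets $F'$ with $|M(F')|=g_i$.

Apply Lemma~\ref{lem:loose} to these sets, and let $\mc T$ consist of the
resulting $m=\lceil k^{1.21}\rceil$ sets. No member of $\mc T$ is blocked.
Each contributes at least $g_i-s$ new points to
$\bigcup_{F'\in\mc T}M(F')$, so $w(\mc T)\ge\lambda^{m(g_i-s)}$. By
Claims~\ref{claim2} and~\ref{claim3},
\[
  \Lambda\ge\Phi\ge e^{-z_iS_i(Y)}z_i^m\,w(\mc T)\ge e^{-1}\lambda^{sm}
  \ge\exp\left(\tfrac12k^{2.11}\beta-1\right).
\]
This contradicts $\ln\Lambda=O(k^{2.1}\beta)$.
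\end{proof}

So $S_B$ wins with probability at least $1/2$, and
Theorem~\ref{thm:main} follows.
\end{proof}

\section{Applications}\label{sec:app}

We prove Theorems~\ref{thm:geom} and~\ref{thm:comb} together. Let $\kappa$
be the number of signs allowed in a template, so that $\kappa=2$ for
geometric lines and $\kappa=1$ for combinatorial lines. In both cases
\[
  \rho\ln\rho=n/\kappa,\qquad\text{and hence}\qquad
  \rho=(1+o(1))\frac{n}{\kappa\ln n}.
\]
We begin with Breaker's side. Sorting the points of a line by the number
of constant coordinates is the idea behind Beck's degree reduction
\cite{Beck}. Thanks to Theorem~\ref{thm:main}, we only have to discard
$o(n)$ points.

\begin{proof}[Proof of part $(i)$ of Theorems~\ref{thm:geom}
and~\ref{thm:comb}]
Fix one template for each line, and let $J$ denote the number of signs in
it. Call a position $a$ \emph{proper} if $a\ne(n+1)/2$. Put
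$A_a=\{a,n+1-a\}$ if $\kappa=2$, and $A_a=\{a\}$ if $\kappa=1$. The
\emph{cost} of a proper position $a$ in the template is the number of
entries of the template that belong to $A_a$. The costs in a template add
up to at most $\kappa(d-J)$.

\begin{claim}\label{claim:deg}
Let $1\le u\le n$ and $x\in[n]^d$. The number of lines which have $x$ in a
proper position of cost at most $\kappa(d-J)/u$ is at most
\[
  n(d+1)\exp\left(\frac{(n+2)d}{u\rho}\right).
\]
\end{claim}

\begin{proof}
Fix the position $a$ and its cost $c$. There are at most $n(d+1)$ choices.
Exactly $J+c$ coordinates of $x$ lie in $A_a$, so $J$ is determined. As
$a$ is proper, the template is determined once we decide which $c$ of
these coordinates are constant. By the binomial theorem, the number of
ways to do so is
\[
  \binom{J+c}{c}\le(1+1/\rho)^J(1+\rho)^c .
\]
We have $\ln(1+\rho)\le\ln\rho+1/\rho=(n+\kappa)/(\kappa\rho)$. So for
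$c\le\kappa(d-J)/u$, the logarithm of the right-hand side is at most
\[
  \frac J\rho+\frac{(n+\kappa)(d-J)}{u\rho}\le\frac{(n+2)d}{u\rho}.
  \qedhere
\]
\end{proof}

Let $t=\lceil n^{0.9}\rceil$, $k=n-t$ and $s=\lceil k^{0.9}\rceil\le t$.
Order the proper positions of each line by increasing cost. There are at
least $n-1$ of them, so the $i$-th has cost at most $\kappa(d-J)/(n-i)$.
Let $F$ consist of the points in the first $k$ positions, and let $K(F)$
consist of the points in the first $3t$ positions. The sets $F$ form a
straight family $\mc F$ on $V=[n]^d$. It is enough for Breaker to win the
game $\mc F$, so we check the remaining conditions of
Theorem~\ref{thm:main}.

Write $\eta=20n^{-1/10}$, so that $d\le(1-\eta)n\rho\beta\le n^2\beta$.
Then $\ln|V|\le n^2\beta\ln n\le k^{2.1}\beta$, which is condition $(ii)$.
Note also that $\ln(n(d+1))\le t\beta$. By Claim~\ref{claim:deg} with
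$u=t$, the logarithm of the maximum degree of $\mc F$ is at most
\[
  t\beta+\frac{n(n+2)}{t}\,\beta\le k^{1.2}\beta,
\]
which is condition $(iii)$. Finally, apply Claim~\ref{claim:deg} with
$u=n-3t$. The number of sets $F$ with $x\in K(F)$ is at most $(b+1)^h$,
where
\[
  h=t+(1-\eta)\frac{n(n+2)}{n-3t}\le t+(1-\eta)(n+4t)
  \le n+5t-\eta n\le n-11t\le k-10s .
\]
This is condition $(iv)$, and so Breaker wins.
\end{proof}

For Maker's side we choose the templates for which the estimate of
Claim~\ref{claim:deg} is nearly tight in every position.

\begin{proof}[Proof of part $(ii)$ of Theorems~\ref{thm:geom}
and~\ref{thm:comb}]
By monotonicity we may assume that
$d=\lceil(1+n^{-1/10})n\rho\beta\rceil$. Put
\[
  r=\left\lfloor\frac{d-2}{n+\kappa\rho}\right\rfloor,\qquad
  j=\lceil\rho r\rceil,\qquad d'=nr+\kappa j .
\]
Then $1\le r\le 2n\beta$ and $d'\le d$, so it suffices to win on
$[n]^{d'}$.

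Consider the templates of length $d'$ which contain each letter of $[n]$
exactly $r$ times and each of the $\kappa$ signs exactly $j$ times. Let
$Q$ be their number, let $\mc F$ be the family of their lines, and let $V$
be the union of these lines. Each line has $\kappa$ templates, so
$|\mc F|=Q/\kappa$.

Let $x$ be the point in position $a$ of one of these templates. If
$\kappa=1$, or if $a$ is proper, then each letter of $A_a$ occurs $j+r$
times in $x$. Hence exactly $\binom{j+r}{r}^\kappa$ of the templates have
$x$ in position $a$. If $\kappa=2$ and $a=(n+1)/2$, then $a$ occurs $2j+r$
times in $x$, and the number of such templates is
$\binom{2j+r}{j}\binom{j+r}{r}\ge\binom{j+r}{r}^2$. Summing over the $n$
positions gives $|V|\le nQ/\binom{j+r}{r}^\kappa$.

Since $r!\le er(r/e)^r$, we have
$\binom{j+r}{r}\ge j^r/r!\ge(e\rho)^r/(er)$. By the definition of $\rho$,
we also have $\kappa\ln(e\rho)=(n+\kappa\rho)/\rho$. Therefore
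\begin{align*}
  \ln\frac{|\mc F|}{|V|}
  &\ge\frac{r(n+\kappa\rho)}{\rho}-\kappa\ln(er)-\ln(\kappa n)\\
  &\ge\frac d\rho-O(\ln n+\beta)
  \ge n\beta+n^{0.9}\beta-O(\ln n+\beta)>n\beta .
\end{align*}
By Lemma~\ref{lem:maker}, Maker wins by playing inside $V$.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:box} and~\ref{lem:maker}}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Consider a box which is still present when the dangers are raised in round
$t$, and call it $y_t$. For $i<t$, let $y_i$ be the box removed by the
second player in round $i$. These $t$ boxes are distinct, so $t\le N$. Let
$a_i$ be the average danger of $y_i,\dots,y_t$ at the start of round $i$.
Then $a_1=0$. In round $i$ the first player raises this average by at most
$q/(t-i+1)$. For $i<t$, the box $y_i$ then has the highest danger among
$y_i,\dots,y_t$, so leaving it out does not raise the average. Thus
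$a_{i+1}\le a_i+q/(t-i+1)$, and the danger of $y_t$ in round $t$ is at
most
\[
  a_t+q\le q\sum_{i=1}^t\frac1i\le q(1+\ln N). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:maker}]
Give a winning set value $0$ if it contains an element of Breaker, and
otherwise value $(b+1)^g$, where $g$ is the number of Maker's elements in
it. Let $\Psi$ be the sum of all values. The \emph{load} of an unclaimed
element is the total value of the winning sets containing it.

Maker always claims an element $x$ of largest load, say $\mu$, and this
raises $\Psi$ by $b\mu$. Any other unclaimed element $y$ lies with $x$ in
at most one winning set, whose value before the move was at most
$(b+1)^{n-2}$. So the load of $y$ is now at most $\mu+b(b+1)^{n-2}$, and
Breaker's reply lowers $\Psi$ by at most $b\mu+b^2(b+1)^{n-2}$. Hence
$\Psi$ falls by less than $(b+1)^n$ in each round. It starts at $|\mc F|$
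and there are at most $|V|$ rounds, so it is positive when the board is
full. Some winning set then contains no element of Breaker, and therefore
belongs to Maker.
\end{proof}

\end{document}
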